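\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}

\title{Quasi-isometric rigidity of solvable groups of type $FP_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
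We show that a finitely generated group quasi-isometric to a solvable group of type $FP_\infty$ is virtually solvable. This extends theorems of Farb--Mosher and Taback--Whyte, as well as the recently announced rigidity theorem for polycyclic groups, which we use as an input. Following Margolis, we recover an almost normal subgroup from the stabilisers of compactly supported cohomology classes. We then show that quasi-isometries act on a set of chambers at infinity of the quotient space, and that amenability forces a chamber to be fixed.
\end{abstract}
\maketitle

\section{Introduction}

Gromov's program asks how much of the algebra of a finitely generated group is determined by its large-scale geometry. A class of groups is \emph{quasi-isometrically rigid} if it contains every finitely generated group quasi-isometric to one of its members. The virtually nilpotent groups form such a class \cite{Gro81}. The virtually solvable groups do not, by examples of Erschler \cite{Dyu00}.

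Erschler's examples are wreath products and are not finitely presented. Farb and Mosher asked whether rigidity is restored for finitely presented solvable groups \cite{FM00b}. This article is concerned with the form that their question takes when finiteness is imposed in every dimension.

\begin{ques}\label{ques:main}
Let $G$ be a solvable group of type $FP_\infty$, for instance one with a finite $K(G,1)$. Must a finitely generated group quasi-isometric to $G$ be virtually solvable?
\end{ques}

Positive answers are known for several families. Farb and Mosher treated the solvable Baumslag--Solitar groups \cite{FM99} and the finitely presented non-polycyclic abelian-by-cyclic groups \cite{FM00a}. The results of Mosher--Sageev--Whyte \cite{MSW03} apply to strictly ascending HNN extensions of finitely generated nilpotent groups. Taback and Whyte treated the groups $\bZ[1/s]\rtimes\bZ^k$, where $k$ is the number of primes dividing $s$ \cite{TW04}. For polycyclic groups, Question \ref{ques:main} is essentially the conjecture of Eskin--Fisher--Whyte. Cases of it were proved in \cite{EFW12,EFW13,Pen11}, and the full conjecture is the main result of a recent preprint:

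\begin{thm}[\cite{OAI26}]\label{thm:polycyclic}
A finitely generated group quasi-isometric to a virtually polycyclic group is virtually polycyclic.
\end{thm}

We answer Question \ref{ques:main} in general.

\begin{thm}\label{thm:rigidity}
Let $G$ be a virtually solvable group of type $FP_\infty$. Every finitely generated group quasi-isometric to $G$ is virtually solvable of type $FP_\infty$.
\end{thm}

Theorem \ref{thm:rigidity} contains Theorem \ref{thm:polycyclic}, and we do not give a new proof of the latter. We use it once, at the end of the argument. In many cases Gromov's theorem can be used in its place:

\begin{cor}\label{cor:triangular}
Let $G$ be a group of upper triangular matrices over $\bQ$ that is of type $FP_\infty$. Then the conclusion of Theorem \ref{thm:rigidity} holds for $G$ independently of Theorem \ref{thm:polycyclic}.
\end{cor}

This applies to the group of all invertible upper triangular $m\times m$ matrices over $\bZ[1/s]$, for any $m$ and $s$. The question of Farb and Mosher for arbitrary finitely presented solvable groups is not settled here.

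Both statements are deduced from the following theorem, whose proof does not use Theorem \ref{thm:polycyclic}. A subgroup is \emph{almost normal} if it is commensurable to each of its conjugates.

\begin{thm}\label{thm:main}
Let $G$ be a virtually solvable group of type $FP_\infty$. There is a polycyclic subgroup $P\leq G$ such that, for every finitely generated group $H$ quasi-isometric to $G$:
\begin{enumerate}
\item $H$ has a finitely generated almost normal subgroup $P'$ quasi-isometric to $P$;
\item there are a finite index subgroup $H_0\leq H$ and a normal subgroup $L\vartriangleleft H_0$ such that $H_0/L$ is virtually nilpotent, and every finitely generated subgroup of $L$ is virtually contained in a conjugate of $P'$.
\end{enumerate}
\end{thm}

Our starting point is an idea of Margolis \cite{Mar18,Mar21}. Over a finite field, only finitely many cohomology classes can be supported in a given ball. A class that can be moved along a subspace therefore gives rise to a subgroup, and quasi-isometries must respect its cosets. In \cite{Mar21} the classes come from coarse separation, and so the quotient space $G/P$ is required to have infinitely many ends. That hypothesis is not available to us: for the triangular $3\times 3$ matrices over $\bZ[1/p]$, the quotient space is a two-dimensional Euclidean building. We observe instead that \emph{every} non-zero top-dimensional class of $G$ has stabiliser commensurable to $P$. This gives the first part of Theorem \ref{thm:main}.

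The second part takes more work. The quotient space is a union of flats, all of which share one chamber at infinity. We use the same cohomology group to show that quasi-isometries permute the chambers. They need not fix the common chamber, as the example of a building shows. However, $H$ is amenable, and we deduce that it does fix this chamber if the quasi-isometry $H\to G$ is suitably chosen. Deep inside a fixed chamber the orbits of $H$ grow polynomially, and a theorem of Trofimov finishes the proof.

Several of these steps have precedents. The action on chambers is modelled on the rigidity theorems of Kleiner--Leeb and Eskin--Farb \cite{KL97,EF97}. Supports of top-dimensional cycles were used to study quasiflats in \cite{BKS16}. Invariant measures on spaces of quasi-isometries are due to Shalom \cite{Sha04}, and the existence of a fixed chamber is in the spirit of \cite{AB98}.

Section \ref{sec:prelim} collects background. Section \ref{sec:boxes} describes the quotient space, and Section \ref{sec:chambers} shows that quasi-isometries preserve fibres and chambers. The results above are proved in Section \ref{sec:rigidity}. Appendix \ref{sec:dualising} computes the dualising module of $G$.

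\section{Preliminaries}\label{sec:prelim}

\subsection*{Coarse geometry}
A map $f$ is a \emph{$K$-quasi-isometry} if its image is $K$-dense and
\[K^{-1}d(x,y)-K\leq d(f(x),f(y))\leq Kd(x,y)+K\]
for all $x,y$. We write $f^{-1}$ for a coarse inverse whose constants depend only on $K$. The $r$-neighbourhood of a set $Z$ is $N_r(Z)$, and $L_g$ denotes left multiplication by $g$. Amenability is invariant under quasi-isometries, and so is type $FP_\infty$ \cite{Alo94}.

Two subgroups of a finitely generated group $\Gamma$ are commensurable exactly when they are at finite Hausdorff distance \cite[Corollary 2.14]{MSW11}. If $P\leq\Gamma$ is almost normal, then $\Gamma/P$ is the vertex set of a connected, locally finite, $\Gamma$-invariant graph. We give $\Gamma/P$ the path metric of such a graph and call it the \emph{quotient space}; see \cite[Section 3]{Mar21}.

\begin{thm}[\cite{Tro84}]\label{thm:trofimov}
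Suppose a group acts vertex-transitively on a connected, locally finite graph of polynomial growth. Then the vertex set has an invariant partition into finite blocks such that the induced permutation group on the set of blocks is virtually nilpotent.
\end{thm}

\subsection*{Coarse cohomology}
Let $\bF$ be the field with two elements. Using the standard resolution, $H^n(\Gamma,\bF\Gamma)$ is computed by the cochains $c:\Gamma^{n+1}\to\bF$ that, for each $r$, are non-zero on only finitely many tuples of diameter at most $r$. This is Roe's coarse cohomology \cite{Roe93}. A quasi-isometry $f:\Gamma'\to\Gamma$ induces an isomorphism $f^*$ by pulling back cochains, and maps at bounded distance induce the same isomorphism. We regard $H^n(\Gamma,\bF\Gamma)$ as a left module, with $L_g^*\alpha=g^{-1}\alpha$.

Let $\cQ_K$ be the set of $K$-quasi-isometries $f:\Gamma'\to\Gamma$ with $d(f(1),1)\leq K$. It is compact in the topology of pointwise convergence. The next two lemmas are versions of the finiteness arguments in \cite{Mar18,Mar21}.

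\begin{lem}\label{lem:finite}
Let $\Gamma$ and $\Gamma'$ be of type $FP_\infty$ and let $\alpha\in H^n(\Gamma,\bF\Gamma)$. The map $f\mapsto f^*\alpha$ is locally constant on $\cQ_K$, and so has finite image $\cF$. If $f$ is any $K$-quasi-isometry and $d(f(x),g)\leq K$, then $f^*(g\alpha)\in x\cF$.
\end{lem}
\begin{proof}
Map a finite type free resolution for $\Gamma'$ to the standard resolution. The image in degree $n$ involves only tuples of diameter at most some $r$. The class of an $n$-cocycle on $\Gamma'$ is therefore determined by its values on these tuples.

Let $c$ represent $\alpha$. It is non-zero on only finitely many tuples of diameter at most $Kr+K$, and their preimages under all $f\in\cQ_K$ lie in one ball. Thus $f^*\alpha$ depends only on the restriction of $f$ to a ball. For the last claim, the map $L_{g^{-1}}\circ f\circ L_x$ lies in $\cQ_K$ and pulls $\alpha$ back to $x^{-1}f^*(g\alpha)$.
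\end{proof}

\begin{lem}\label{lem:stabilisers}
With $f$ and $\alpha$ as above, $f(\Stab(f^*\alpha))$ is at finite Hausdorff distance from $\Stab(\alpha)$.
\end{lem}
\begin{proof}
For each $g\in\Stab(\alpha)$ choose $x_g$ with $d(f(x_g),g)\leq K$. Then $x_g^{-1}f^*\alpha\in\cF$, so the $x_g$ lie in finitely many right cosets of $\Stab(f^*\alpha)$. Hence $\Stab(\alpha)$ lies in a bounded neighbourhood of $f(\Stab(f^*\alpha))$. The same argument for $f^{-1}$ gives the other inclusion.
\end{proof}

\subsection*{Solvable groups of type $FP_\infty$}
The following structure theorem rests on work of Baumslag--Bieri, Bieri--Strebel, Hillman--Linnell and Kropholler.

\begin{thm}[\cite{Kro93}, {\cite[Theorem 1.1]{KMN09}}]\label{thm:structure}
Let $G$ be an elementary amenable group of type $FP_\infty$. Then $G$ is virtually a torsion-free solvable group of finite rank. If it is not virtually polycyclic, there are a normal subgroup $N$ with $G/N$ virtually abelian, a finitely generated virtually nilpotent subgroup $B$, and an element $t\in G$, such that
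\begin{equation}\label{eqn:ascending}
tBt^{-1}\leq B\quad\text{and}\quad N=\bigcup_{j\geq0}t^{-j}Bt^{j}.
\end{equation}
\end{thm}

Finitely generated torsion-free solvable groups of finite rank are linear over $\bQ$; see \cite[Section 5.1]{LR04}. By the Lie--Kolchin theorem, we can therefore find a torsion-free finite index normal subgroup of $G$ that is linear over $\bQ$, and whose commutator subgroup is unipotent and contained in $N$. Condition (\ref{eqn:ascending}) is preserved when $N$ is replaced by this commutator subgroup, $B$ by its intersection with it, and $t$ by a power.

Theorem \ref{thm:main} is trivial if $G$ is virtually polycyclic, and is unaffected by passing to a finite index subgroup of $G$. \emph{From now on we assume that $G\leq GL_m(\bZ[1/s])$ is torsion-free and of type $FP_\infty$, that $N\vartriangleleft G$ is unipotent and not finitely generated, that $G/N$ is abelian, that $G/\langle N,t\rangle$ is free abelian, and that (\ref{eqn:ascending}) holds with $B$ finitely generated.}

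\section{Boxes and flats}\label{sec:boxes}

In this section we define $P$ and describe the quotient space $G/P$. A bar denotes closure in $\prod_{p\mid s}GL_m(\bQ_p)$.

A subgroup of $N$ is finitely generated if and only if it is relatively compact, because unipotent subgroups of $GL_m(\bZ)$ are finitely generated and finitely generated unipotent groups have bounded denominators. In particular, $N\cap GL_m(\bZ)$ lies in some $t^{-j}Bt^j$. It follows that $\ol B$ is a compact open subgroup of $\ol N$ and that $\ol N=\bigcup_j t^{-j}\ol Bt^j$. Replacing $B$ by $\ol B\cap N$, we assume that these two groups are equal. Define
\begin{align*}
U&=\{g\in\ol G\mid t^jgt^{-j}\to1\text{ as }j\to+\infty\},\\
M&=\{g\in\ol G\mid \{t^jgt^{-j}\}_{j\in\bZ}\text{ is relatively compact}\}.
\end{align*}

\begin{prop}\label{prop:levi}
The subgroups $U$ and $M$ are closed, and the following hold.
\begin{enumerate}
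\item $\ol G=U\rtimes M$ and $\ol N=U\rtimes M_0$, where $M_0=\bigcap_jt^j\ol Bt^{-j}$.
\item $U=\exp(\fu)$, where $\fu=\bigoplus_{p\mid s}\fu_p$ is non-zero and each $\fu_p$ is a nilpotent Lie algebra over $\bQ_p$.
\item There is an $M$-invariant decomposition $\fu=\bigoplus_i\fu_i$ into non-zero subspaces of the $\fu_p$,and there are homomorphisms $\chi_i:M\to\bQ\ln p$ with $\chi_i(t)<0$, such that the ratio of $\lVert\Ad(m)v\rVert$ to $e^{\chi_i(m)}\lVert v\rVert$ is bounded away from $0$ and $\infty$ for $m\in M$ and $0\neq v\in\fu_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Conjugation by $t$ is a linear map on matrices. The two conditions say that $g-1$ lies in its contracting and its bounded subspace respectively. So $U$ and $M$ are closed, $U\cap M=1$, and $U$ is unipotent.

(1): Let $g\in\ol G$. Since $\ol G/\ol N$ is abelian, $tgt^{-1}=ng$ with $n\in t^{-l}\ol Bt^l$ for some $l$. By induction $t^jgt^{-j}\in (t^{-l}\ol Bt^l)g$ for all $j\geq0$. Thus every forward orbit is relatively compact, and \cite[Proposition 3.4 and Corollary 3.17]{BW04} show that $U$ is normal and $\ol G=UM$. Again as $\ol G/\ol N$ is abelian, $U\leq\ol N$. The conjugates $t^jgt^{-j}$ of an element $g\in M\cap\ol N$ all lie in a single $t^{-l}\ol Bt^l$, so $g\in M_0$. The converse holds because $M_0$ is compact and normalised by $t$.

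(2): The closure of a unipotent cyclic group contains the $p$-components of its generator. So $U$ is a product of closed subgroups of the groups $GL_m(\bQ_p)$. Each factor is a $p$-adic Lie group, and agrees near the identity with the exponential of its Lie algebra $\fu_p$. Conjugating by negative powers of $t$ shows that they agree everywhere. If $U$ were trivial then $\ol N$ would be compact, and $N$ would be finitely generated.

(3): The group $M/M_0\cong\ol G/\ol N$ is abelian and has a finitely generated dense subgroup. So $M$ has a compact open normal subgroup $M_1$ such that $M/M_1$ is abelian, generated by finitely many elements $m_1,\dots,m_l$. Decompose each $\fu_p$ according to the absolute values of the eigenvalues of $\Ad(m_j)$. Over $\bQ_p$, the summand for the absolute value $r$ consists of the vectors $v$ for which $\lVert\Ad(m_j)^nv\rVert$ is comparable to $r^n\lVert v\rVert$ for all $n\in\bZ$, and the comparison is uniform in $v$. Since $m_j^n$ commutes with $M$ modulo the compact group $M_1$, these summands are $M$-invariant. Let the $\fu_i$ form the common refinement of the $l$ decompositions, and put $\chi_i(m)=(\dim\fu_i)^{-1}\ln\lvert\det(\Ad(m)|_{\fu_i})\rvert_p$. Writing $m\in m_1^{n_1}\cdots m_l^{n_l}M_1$ gives the estimate. Finally, $\chi_i(t)<0$ because $t$ contracts $U$.
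\end{proof}

Let $M^1=\bigcap_i\ker\chi_i$ and $A=M/M^1$. Then $A\cong\bZ^k$ with $k\geq1$. We call the quotient map $\hgt:\ol G\to A$ the \emph{height}, and we extend the $\chi_i$ to linear functionals on $A\otimes\bR$. Each is a multiple of a rational functional, and so they span the dual space. All of them are positive on $\tau\coloneqq-\hgt(t)$.

The group $\ol G$ acts on $U$ by $(um)\cdot\xi=u\,m\xi m^{-1}$. By Proposition \ref{prop:levi}(3), the intersection of the $M^1$-conjugates of a compact open subgroup of $U$ is again open. Call it $V$. For $a\in A$, let $V_a=mVm^{-1}$, where $m\in M$ has height $a$.

\begin{defn}
A \emph{box of height $a$} is a coset $\xi V_a\subseteq U$. We let $X$ be the set of all boxes, and let $P$ be the stabiliser in $G$ of the box $V$. The \emph{flat} through $\xi\in U$ is $F_\xi=\{\xi V_a\mid a\in A\}\subseteq X$.
\end{defn}

An element of non-zero height preserves no non-empty compact open set, so the height of a box is well-defined. The group $\ol G$ acts transitively on $X$, and the stabiliser of $V$ is the open subgroup $VM^1$. Thus $X=G/P$.

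Let $D$ be the $G$-module of locally constant, compactly supported functions $U\to\bF$. It is spanned by the indicator functions $1_x$ of boxes $x\in X$.

\begin{lem}\label{lem:P}
The subgroup $P$ is polycyclic and almost normal. The stabiliser in $G$ of any non-zero element of $D$ is commensurable to $P$.
\end{lem}
\begin{proof}
The group $P\cap N$ lies in the compact group $VM_0$, so it is finitely generated and nilpotent. As $P/(P\cap N)$ is finitely generated abelian, $P$ is polycyclic. A $P$-orbit in $X$ consists of boxes of one height inside a compact set, so it is finite. Hence $P$ is almost normal, and each $\alpha\in D$ is fixed by a finite index subgroup of $P$.

Suppose $\alpha\neq0$, and pick a box $x$ contained in the support of $\alpha$. The translates of $x$ under $\Stab(\alpha)$ stay inside this compact set. So every $\chi_i$ is bounded above on the subgroup $\hgt(\Stab(\alpha))$, which is therefore trivial. It follows that $x$ has finitely many such translates. Since $\Stab(x)$ is conjugate to $P$, the result follows.
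\end{proof}

We give $X$ the metric of the quotient space, which is $\ol G$-invariant. For $\xi,\eta\in U$, write $\log(\xi^{-1}\eta)=\sum_iv_i$ with $v_i\in\fu_i$, and set
\[\rho_i(\xi,\eta)=\ln\lVert v_i\rVert\in[-\infty,\infty).\]

\begin{lem}\label{lem:flats}
There is a constant $C_0$, and for each $r$ a constant $C_r$, such that for all $\xi,\eta\in U$ and $a\in A$:
\begin{enumerate}
\item $\hgt:F_\xi\to A$ is a $C_0$-quasi-isometry;
\item if $\chi_i(a)\geq\rho_i(\xi,\eta)+C_0$ for all $i$, then $\xi V_a=\eta V_a$;
\item if $\xi V_a\in N_r(F_\eta)$, then $\chi_i(a)\geq\rho_i(\xi,\eta)-C_r$ for all $i$;
\item $N_r(F_\xi)\cap N_r(F_\eta)\subseteq N_{C_r}(F_\xi\cap F_\eta)$.
\end{enumerate}
\end{lem}
\begin{proof}
The height is Lipschitz on $X$, and $F_\xi$ is a translate of the $M$-orbit of $V$. This gives (1). Choose $m\in M$ of height $a$. The boxes $\xi V_a$ and $\eta V_a$ are equal if $m^{-1}\xi^{-1}\eta m\in V$. If $\xi V_a\in N_r(F_\eta)$, then translating by $(\xi m)^{-1}$ shows that $m^{-1}\xi^{-1}\eta m$ lies in a compact set depending only on $r$. So (2) and (3) follow from Proposition \ref{prop:levi}(3). For (4), adding a bounded multiple of $\tau$ to $a$ turns the inequalities in (3) into those in (2).
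\end{proof}

The following proposition, proved in Appendix \ref{sec:dualising}, allows quasi-isometries to act on $D$.

\begin{prop}\label{prop:dualising}
There is an $n$ such that $H^n(G,\bF G)\cong D$ as $G$-modules.
\end{prop}

\section{Quasi-isometries preserve fibres and chambers}\label{sec:chambers}

\subsection*{Fibres}
We identify $H^n(G,\bF G)$ with $D$.

\begin{prop}\label{prop:fibres}
Let $H$ be a finitely generated group quasi-isometric to $G$. Then $H$ has a finitely generated almost normal subgroup $P'$, quasi-isometric to $P$, with the following property. For each $K$ there is an $R$ such that every $K$-quasi-isometry $f:H\to G$ sends each coset $xP'$ to within Hausdorff distance $R$ of $f(x)P$, and induces an $R$-quasi-isometry $H/P'\to X$. If $H=G$, we can take $P'=P$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:stabilisers} and \ref{lem:P}, the stabiliser of any non-zero class in $H^n(H,\bF H)$ is at finite Hausdorff distance from $f^{-1}(P)$. All these stabilisers are therefore commensurable. Let $P'$ be one of them. Its conjugates are also such stabilisers, so $P'$ is almost normal. It is coarsely equivalent to $P$, hence finitely generated and quasi-isometric to $P$.

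Apply Lemma \ref{lem:finite} to $\alpha=1_V$, whose stabiliser is $P$. We obtain a finite set $\cF$ of non-zero classes that depends only on $K$. If $f(x)$ and $f(x')$ both lie within $K$ of $gP$, then
\[x\beta=f^*(g\alpha)=x'\beta'\]
for some $\beta,\beta'\in\cF$. Thus $x^{-1}x'$ takes $\beta'$ to $\beta$. The elements that do this, for some pair in $\cF$, form finitely many cosets of subgroups commensurable to $P'$. They consequently lie in a bounded neighbourhood of $P'$.

We have shown that $f^{-1}$ sends each $P$-coset into a uniform neighbourhood of a $P'$-coset. Exchanging the roles of $G$ and $H$ gives the corresponding statement for $f$, and hence the bound on Hausdorff distance. The induced maps between $H/P'$ and $X$ are coarsely Lipschitz and coarsely inverse to each other, with uniform constants.
\end{proof}

We use the same letter for a quasi-isometry and for the map it induces on quotient spaces.

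\subsection*{Measures}
A \emph{measure} is an element $\mu$ of the dual space $D^*$. We write $\mu(W)$ for $\mu(1_W)$ when $W\subseteq U$ is compact and open. The \emph{support} of $\mu$ is
\[\supp\mu=\{x\in X\mid\mu(x)\neq0\}.\]
For example, the support of the point mass $\delta_\xi$ is $F_\xi$. A measure is \emph{atomic} if it is a finite sum of point masses. Quasi-isometries $\phi:G\to G$ act on measures by $\phi\mu=\mu\circ\phi^*$.

\begin{lem}\label{lem:supports}
If $\phi$ is a $K$-quasi-isometry of $G$, then the Hausdorff distance between $\supp(\phi\mu)$ and $\phi(\supp\mu)$ is bounded in terms of $K$.
\end{lem}
\begin{proof}
Let $y=gV$ be a box, and choose $x\in G$ with $d(\phi(x),g)\leq K$. By Lemma \ref{lem:finite}, $x^{-1}\phi^*1_y$ lies in a fixed finite subset of $D$. So $\phi^*1_y$ is a sum of functions $1_z$ with $d(\phi(z),y)$ uniformly bounded. If $y\in\supp(\phi\mu)$, one of these boxes $z$ lies in $\supp\mu$. Now argue in the same way with $\phi^{-1}$.
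\end{proof}

For $Z\subseteq X$, let $v_Z(R)$ be the number of points of $Z$ within distance $R$ of $V$.

\begin{lem}\label{lem:atomic}
A measure $\mu$ is atomic if and only if $v_{\supp\mu}(R)=O(R^k)$. In particular, quasi-isometries of $G$ take atomic measures to atomic measures.
\end{lem}
\begin{proof}
The support of an atomic measure lies in finitely many flats, so it satisfies the bound.

Conversely, suppose $\supp\mu$ contains $q$ boxes of height $a_0$. We have $V_a\leq V_{a_0}$ for all $a$ in a translate of the non-empty open cone on which every $\chi_i$ is negative. For each such $a$, each of the $q$ boxes contains a box of height $a$ with non-zero mass. The two boxes lie on a common flat, so their distance is $O(\lvert a-a_0\rvert)$. Hence $\liminf_R v_{\supp\mu}(R)/R^k\geq cq$, where $c>0$ depends only on $X$. The growth bound thus bounds $q$ independently of $a_0$.

Choose $l$ so that the subgroups $V_{-jl\tau}$, $j\geq 0$, are nested. They form a neighbourhood basis of the identity. The number of boxes of height $-jl\tau$ with non-zero mass is bounded and non-decreasing in $j$, so it is eventually constant. From then on, these boxes form finitely many nested sequences, which shrink to points $\xi_1,\dots,\xi_q$. The measure $\mu$ agrees with $\sum\delta_{\xi_j}$ on all boxes of these heights, and such boxes span $D$.
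\end{proof}

\subsection*{Chambers}
The hyperplanes $\ker\chi_i\subseteq A\otimes\bR$ are called \emph{walls}. Let $\cC$ be the finite set of open cones into which they divide $A\otimes\bR$. For $C\in\cC$, define
\[U_C=\exp\Big(\bigoplus_{\chi_i>0\text{ on }C}\fu_i\Big).\]
This is the set of elements of $U$ contracted by $m^{-1}$, for any $m\in M$ with height in $C$. It is therefore a closed subgroup normalised by $M$. Distinct cones give distinct subgroups.

\begin{defn}
A \emph{chamber of type $C$} is a coset $b=\xi U_C$. Its \emph{sector} is $\Sigma_b=\{\xi V_a\mid a\in A\cap C\}$, for a fixed choice of $\xi\in b$.
\end{defn}

The cone containing $\tau$ gives the single chamber $U$, which is fixed by $G$. The chambers of the opposite type are the points of $U$. If $\mu$ is atomic, then $\mu(b)\in\bF$ makes sense for every chamber $b$, and is non-zero for only finitely many $b$.

\begin{prop}\label{prop:chambers}
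Let $\phi$ be a quasi-isometry of $G$. For each chamber $b$ there is a unique chamber $\phi b$ such that $(\phi\mu)(\phi b)=\mu(b)$ for all atomic $\mu$. This defines an action of the quasi-isometry group of $G$ on the set of chambers, extending the action of $G$.
\end{prop}
\begin{proof}
Call $Z\subseteq X$ \emph{negligible} if $v_Z(R)=o(R^k)$. Say that $Z$ and $Z'$ \emph{overlap} if $N_r(Z)\cap N_r(Z')$ is not negligible for some $r$. Whether two sets overlap is preserved by quasi-isometries, and is unaffected by changing either set by a negligible set or by a finite Hausdorff distance.

No sector is negligible. On the other hand, the part of a flat with height in a bounded neighbourhood of the walls is negligible. Let $\xi,\eta\in U$, and let $a\in C$ be far enough from the walls. By Lemma \ref{lem:flats}, $\xi V_a=\eta V_a$ if $\xi U_C=\eta U_C$, and otherwise $\xi V_a$ is far from $F_\eta$. Sectors of different types can be close only near the walls. We conclude that:
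\begin{enumerate}
\item the sectors of distinct chambers do not overlap;
\item if $\mu$ is atomic, then $\supp\mu$ differs from $\bigcup_{\mu(b)\neq0}\Sigma_b$ by a negligible set.
\end{enumerate}

Given $b$, choose an atomic $\mu$ with $\mu(b)\neq0$. By (2) and Lemmas \ref{lem:supports} and \ref{lem:atomic}, all but a negligible part of $\phi(\Sigma_b)$ lies in a bounded neighbourhood of finitely many sectors. So $\phi(\Sigma_b)$ overlaps some $\Sigma_{b'}$.

Let $\nu$ be any atomic measure. If $\nu(b)\neq0$, then $\supp(\phi\nu)$ overlaps $\Sigma_{b'}$, and so $(\phi\nu)(b')\neq0$ by (1) and (2). The converse follows by using $\phi^{-1}$. As $\bF$ has two elements, $(\phi\nu)(b')=\nu(b)$. Point masses distinguish chambers, so $b'$ is unique. The last assertion follows from uniqueness.
\end{proof}

\begin{cor}\label{cor:points}
Suppose the $K$-quasi-isometry $\phi$ fixes the chamber $U$. Then there is a permutation $\xi\mapsto\phi\xi$ of $U$ with $\phi\delta_\xi=\delta_{\phi\xi}$. The Hausdorff distances from $\phi(F_\xi)$ to $F_{\phi\xi}$, and from $\phi(F_\xi\cap F_\eta)$ to $F_{\phi\xi}\cap F_{\phi\eta}$, are bounded in terms of $K$.
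\end{cor}
\begin{proof}
An atomic measure with $\mu(U)=1$ is non-zero on at least one chamber of each type. Since points are chambers, it is non-zero on exactly $\lvert\cC\rvert$ chambers if and only if it is a point mass. Both conditions are preserved by $\phi$ and $\phi^{-1}$. The remaining claims follow from Lemmas \ref{lem:supports} and \ref{lem:flats}(4).
\end{proof}

\section{QI rigidity of solvable groups}\label{sec:rigidity}

Fix a finitely generated group $H$ quasi-isometric to $G$, and let $P'$ be as in Proposition \ref{prop:fibres}. Given a quasi-isometry $f:H\to G$ and $h\in H$, set
\[\phi_h=f\circ L_h\circ f^{-1}.\]
These are quasi-isometries of $G$ with uniform constants. Theorem \ref{thm:main} follows from the next two propositions.

\begin{prop}\label{prop:fixed}
The quasi-isometry $f$ can be chosen so that every $\phi_h$ fixes the chamber $U$.
\end{prop}

Let $x_n=V_{n\tau}$. These boxes lie on the flat $F_1$ through the identity, and go deep into the sector of $U$.

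\begin{prop}\label{prop:displacement}
Let $f$ be as in Proposition \ref{prop:fixed}. There are a finite index subgroup $H_0\leq H$ and a constant $R$ with the following property. For each $h\in H_0$, the sequence $d(\phi_h(x_n),x_n)$ is bounded, and $\phi_h(x_n)\in N_R(F_1)$ for all sufficiently large $n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is contained in Proposition \ref{prop:fibres}. For (2), let $y_n=f^{-1}(x_n)\in H/P'$ and fix a non-principal ultrafilter $\omega$ on $\mathbb N$. The subgroup
\[S=\{h\in H_0\mid hy_n=y_n\text{ for $\omega$-almost every }n\}\]
has the property that each of its finitely generated subgroups lies in a conjugate of $P'$. By Proposition \ref{prop:displacement}, the formula
\[d_\omega(hS,h'S)=\lim_\omega d(hy_n,h'y_n)\]
defines an $H_0$-invariant, integer-valued metric on $H_0/S$.

Take finitely many distinct points $h_jS$ within distance $r$ of $S$. For $\omega$-almost every $n$, the points $h_jy_n$ are distinct, lie within $r$ of $y_n$, and are sent by $f$ into a uniform neighbourhood of $F_1$. Since $F_1$ is quasi-isometric to $\bZ^k$, there are at most $c(r+1)^k$ of them, where $c$ is independent of $r$.

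Choose $r_0$ so that a finite generating set of $H_0$ moves the point $S$ by at most $r_0$. Join two points of $H_0/S$ if they are at distance at most $r_0$. The resulting graph is connected, locally finite and of polynomial growth, and $H_0$ acts transitively on its vertices. Let $L$ be the kernel of the action of $H_0$ on the blocks given by Theorem \ref{thm:trofimov}. Then $H_0/L$ is virtually nilpotent. Blocks are finite, so $L\cap S$ has finite index in $L$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity} and Corollary \ref{cor:triangular}]
By Theorem \ref{thm:polycyclic}, $P'$ is virtually polycyclic. So $L$ is locally virtually polycyclic and $H$ is elementary amenable. As $H$ is of type $FP_\infty$, Theorem \ref{thm:structure} shows that it is virtually solvable.

Now suppose $G$ is triangular over $\bQ$. The adjoint action of $P$ on the Lie algebra of its unipotent part preserves a lattice and has rational eigenvalues. These eigenvalues must be $\pm1$, so $P$ is virtually nilpotent. Then $P'$ is virtually nilpotent by \cite{Gro81}, and we conclude as before.
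\end{proof}

\subsection*{Finding a fixed chamber}
\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Choose $K$ so that the compact space $\Omega$ of $K$-quasi-isometries $f:H\to G$ with $f(1)=1$ is non-empty. The group $H$ acts continuously on $\Omega$ by
\[h\cdot f=L_{f(h^{-1})^{-1}}\circ f\circ L_{h^{-1}}.\]
As $H$ is amenable, there is an invariant Borel probability measure $\nu$ on $\Omega$. For $f,f'\in\Omega$, define the chamber $b(f,f')=(f\circ f'^{-1})U$. Since $G$ fixes $U$, we have
\begin{equation}\label{eqn:equivariance}
b(h^{-1}\cdot f,h^{-1}\cdot f')=f(h)^{-1}b(f,f').
\end{equation}
We claim that $b(f,f')=U$ for $\nu^2$-almost every pair. It suffices to show that, for each compact open set $W\subseteq U$, the set
\[E_W=\{(f,f')\mid b(f,f')\neq U\text{ and }b(f,f')\cap W\neq\emptyset\}\]
is null.

We first check measurability. Let $(W_j)$ be an increasing exhaustion of $U$ by compact open sets. By Proposition \ref{prop:chambers}, the indicator function of $b(f,f')$ is the pointwise limit of the functions $(f^*)^{-1}f'^*1_{W_j}\in D$. Each of these is locally constant in $(f,f')$ by Lemma \ref{lem:finite}. So the relation $\xi\in b(f,f')$ is Borel in $(f,f',\xi)$. Hence $E_W$ is analytic, and in particular measurable.

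Fix $q\in\mathbb N$ and a cone $C$ with $U_C\neq U$. A proper subalgebra of a nilpotent Lie algebra lies in an ideal of codimension one. So for some $p$ there is a continuous epimorphism $U\to\bQ_p$ that kills $U_C$. We can thus find $q$ left translates of $W$ in $U$ such that no chamber of type $C$ meets two of them. The stabiliser of $W$ in $\ol G$ is open, so these translates have the form $g_1W,\dots,g_qW$ with $g_j\in G$.

For a chamber $b$ of type $C$, let $Z_b=\{g\in G\mid gW\cap b\neq\emptyset\}$. The sets $Z_bg_j^{-1}$ are pairwise disjoint. Indeed, if $z$ lay in two of them, then the chamber $z^{-1}b$ would meet two of the sets $g_jW$.

Let $\Phi\subseteq H$ be finite, let $f\in\Omega$, and put $\Phi_b=\{h\in\Phi\mid f(h)\in Z_b\}$. The fibres of $f$ have bounded size. So the elements $f(h)g_j^{-1}$, for $h\in\Phi_b$ and $1\leq j\leq q$, number at least $q\lvert\Phi_b\rvert/K_1$. They all lie within distance $K$ of $f(N_r(\Phi))$, where $r$ depends only on $K$ and the $g_j$. It follows that
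\[q\lvert\Phi_b\rvert\leq K_2\lvert N_r(\Phi)\rvert.\]
Here $K_1$ and $K_2$ depend only on $K$ and the two groups. There are finitely many cones, so one $r$ works for all of them. By amenability we may choose $\Phi$ with $\lvert N_r(\Phi)\rvert\leq2\lvert\Phi\rvert$.

By (\ref{eqn:equivariance}), every pair $(f,f')$ is now moved into $E_W$ by $h^{-1}$ for at most $2K_2\lvert\Phi\rvert/q$ elements $h\in\Phi$. Integrating, and using invariance, we get $\nu^2(E_W)\leq2K_2/q$. As $q$ is arbitrary, the claim is proved.

By Fubini's theorem there is an $f$ with $b(f,f')=U$ for almost every $f'$. Given $h\in H$, choose $f'$ such that $b(f,f')=b(f,h\cdot f')=U$. Since $G$ fixes $U$,
\[U=b(f,h\cdot f')=(f\circ L_h\circ f'^{-1})U=\phi_h\,b(f,f')=\phi_hU.\qedhere\]
\end{proof}

\subsection*{Displacement inside the fixed chamber}
We fix $f$ as in Proposition \ref{prop:fixed}. By Corollary \ref{cor:points}, $H$ acts on the set $U$, and $\phi_h(F_\xi)$ is uniformly Hausdorff close to $F_{h\xi}$. In the rest of this section, the word ``uniformly'' and the symbol $O(1)$ refer to bounds that depend only on $G$, $H$ and $f$.

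Let $\Lambda$ consist of one functional from each ray $\bR_{>0}\chi_i$. No two elements of $\Lambda$ are proportional, as all are positive on $\tau$. For $x\in X$ we abbreviate $\lambda(\hgt(x))$ to $\lambda(x)$.

\begin{lem}\label{lem:walls}
There are a homomorphism $\pi:H\to\mathrm{Sym}(\Lambda)$, a constant $K'$, and functions $u^\lambda_{h,\xi}:\bR\to\bR$ such that
\begin{equation}\label{eqn:walls}
(\pi_h\lambda)(\phi_h(x))=u^\lambda_{h,\xi}(\lambda(x))+O(1)\quad\text{for all }x\in F_\xi.
\end{equation}
Each of these functions $u$ satisfies, for $c\leq c'$,
\begin{equation}\label{eqn:increasing}
(c'-c)/K'-K'\leq u(c')-u(c)\leq K'(c'-c)+K'.
\end{equation}
\end{lem}
\begin{proof}
Identify each flat with $A$ using the height. Then $\phi_h$ induces uniform quasi-isometries $\psi_{h,\xi}:A\to A$, given by $a\mapsto\hgt(\phi_h(\xi V_a))$.

The chambers containing two distinct points $\xi$ and $\eta$ correspond to the cones on which $\chi_i>0$ whenever $\rho_i(\xi,\eta)\neq-\infty$. Their number is $\lvert\cC\rvert/2$ if and only if all of these $\chi_i$ lie on a single ray. By Proposition \ref{prop:chambers}, $H$ preserves the set of pairs with this property. For such a pair, Lemma \ref{lem:flats} shows that $F_\xi\cap F_\eta$ is uniformly close to a half-space $\{\lambda\geq c\}$ of $F_\xi$. Every $\lambda\in\Lambda$ and $c\in\bR$ arises in this way from some $\eta$.

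By Corollary \ref{cor:points}, $\psi_{h,\xi}$ therefore sends each half-space $\{\lambda\geq c\}$ uniformly close to a half-space $\{\lambda'\geq c'\}$. Two of these half-spaces are at finite Hausdorff distance exactly when they use the same functional. So $\lambda\mapsto\lambda'$ is a permutation $\pi_{h,\xi}$ that does not depend on $c$. Put $u^\lambda_{h,\xi}(c)=c'$. A quasi-isometry of $A$ coarsely preserves the boundaries of these half-spaces, their nesting, and the distances between them. This gives (\ref{eqn:walls}), with $\pi_{h,\xi}$ in place of $\pi_h$, and also (\ref{eqn:increasing}).

Suppose that $\pi_{h,\xi}\lambda\neq\pi_{h,\eta}\lambda$. The intersection $F_\xi\cap F_\eta$ contains balls of $F_\xi$ of arbitrarily large radius $r$. In such a ball there are on the order of $r^{k-1}$ points at which $\lambda$ is constant up to $O(1)$. Their images under $\psi_{h,\xi}$ form a set of diameter $O(r)$ on which two independent functionals are constant up to $O(1)$. Such a set has $O(r^{k-2})$ points, a contradiction. Thus $\pi_{h,\xi}=\pi_h$ is independent of $\xi$. It is a homomorphism because $\psi_{hh',\xi}$ is at bounded distance from $\psi_{h,h'\xi}\circ\psi_{h',\xi}$.
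\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:displacement}]
Let $H_0=\ker\pi$. Call $\lambda\in\Lambda$ \emph{extreme} if it vanishes on a facet of the cone containing $\tau$. In that case there is an $e\in A$ on which $\lambda$ is zero and all the other elements of $\Lambda$ are positive. The extreme functionals span the dual of $A\otimes\bR$.

Fix an extreme $\lambda$ and drop it from the notation. Say that $\xi$ and $\eta$ are \emph{$c$-close} if $F_\xi\cap F_\eta$ contains a point $x$ with $\lambda(x)\leq c$. The following hold for $h,h'\in H_0$.
\begin{enumerate}
\item If $\xi$ and $\eta$ are $c$-close, then $u_{h,\xi}(c')=u_{h,\eta}(c')+O(1)$ for all $c'\geq c$.
\item If $\xi$ and $\eta$ are $c$-close, then $h\xi$ and $h\eta$ are $(u_{h,\xi}(c)+O(1))$-close.
\item $u_{hh',\xi}=u_{h,h'\xi}\circ u_{h',\xi}+O(1)$.
\item If consecutive terms of a finite sequence in $U$ are $c$-close, then its first and last terms are $(c+O(1))$-close, regardless of its length.
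\end{enumerate}
For (1), move in the direction of $\tau$ to find a point $x\in F_\xi\cap F_\eta$ with $\lambda(x)=c'+O(1)$, and apply (\ref{eqn:walls}) on both flats. Items (2) and (3) follow from Corollary \ref{cor:points} and Lemma \ref{lem:walls}. For (4), choose $a\in A$ with $\lambda(a)$ exceeding $c$ by a sufficiently large uniform amount. Add a large multiple of $e$ to $a$. By parts (2) and (3) of Lemma \ref{lem:flats}, consecutive terms then lie in the same box of height $a$. Hence all the terms do.

Fix $h\in H_0$. Let $\xi_0=1\in U$, $\xi_n=h^n\xi_0$ and $u=u_{h,\xi_0}$, and choose $c_*$ so that $\xi_0$ and $\xi_1$ are $c_*$-close. We claim that $u(c)-c$ is bounded above for large $c$.

We may assume there is a $c_0\geq c_*$ for which $\Delta=u(c_0)-c_0$ exceeds a large uniform constant, as otherwise there is nothing to prove. Put $c_n=u_{h^n,\xi_0}(c_0)$ for $n\geq1$. By (3) and (1),
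\[c_{n+1}=u_{h^n,\xi_1}(c_1)+O(1)=u_{h^n,\xi_0}(c_1)+O(1).\]
Since $c_1-c_0=\Delta$, (\ref{eqn:increasing}) gives
\[1\leq c_{n+1}-c_n\leq K'\Delta+O(1).\]
By (2), the points $\xi_n$ and $\xi_{n+1}$ are $(c_n+O(1))$-close. The sequence $(c_n)$ is increasing, so (4) shows that $\xi_0$ and $\xi_n$ are $(c_n+O(1))$-close. Using (1), (3) and (\ref{eqn:increasing}), we obtain
\[u(c_n)=u_{h,\xi_n}(c_n)+O(1)=c_{n+1}+O(1).\]
The $c_n$ tend to infinity with bounded gaps, and so the claim follows from (\ref{eqn:increasing}).

For large $c$, (1) and (3) give $u_{h^{-1},\xi_0}(u(c))=c+O(1)$. Applying the claim to $h^{-1}$, we see that $c-u(c)$ is also bounded above for large $c$. As $\lambda(x_n)\to\infty$, it follows that $\lambda(\phi_h(x_n))-\lambda(x_n)$ is bounded in $n$.

This holds for every extreme $\lambda$, so $\hgt(\phi_h(x_n))-n\tau$ is bounded. Now $\phi_h(x_n)$ is uniformly close to a box $z_n\in F_{\xi_1}$, and $\hgt(z_n)-n\tau$ is bounded too. By Lemma \ref{lem:flats}(2), $z_n$ lies in $F_{\xi_0}=F_1$ for all large $n$. By Lemma \ref{lem:flats}(1), $d(z_n,x_n)$ is bounded.
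\end{proof}

\appendix
\section{The dualising module}\label{sec:dualising}

\begin{proof}[Proof of Proposition \ref{prop:dualising}]
Let $G_1=\langle N,t\rangle$. Since $t$ has non-zero height, $G_1=N\rtimes\langle t\rangle$ is an ascending HNN extension of $B$.

The group $B$ is finitely generated, torsion-free and nilpotent, so it is a Poincar\'e duality group of some dimension $d$. Thus $H^j(B,\bF G_1)$ is zero for $j\neq d$, and is $\bF[G_1/B]$ for $j=d$. Restriction to a finite index subgroup $B'$ sends a coset of $B$ to the sum of the $B'$-cosets that it contains. The Mayer--Vietoris sequence therefore computes $H^*(G_1,\bF G_1)$ from the map
\[\partial:\bF[G_1/B]\to\bF[G_1/B],\qquad \partial(gB)=gB+\sum_{b\in B/tBt^{-1}}gbtB.\]
Considering the terms of lowest $t$-exponent shows that $\partial$ is injective. Hence $G_1$ is a duality group over $\bF$ of dimension $d+1$, with dualising module $D_1=\operatorname{coker}\partial$.

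Let $W=\ol B\cap U$. By Proposition \ref{prop:levi}(1), $\ol B=WM_0$, and so $B$ preserves $W$. As $B=\ol B\cap N$, there are natural bijections
\[N/t^jBt^{-j}\cong\ol N/t^j\ol Bt^{-j}\cong U/t^jWt^{-j}.\]
So $gB\mapsto gW$ matches the cosets of $t$-exponent $j$ with the cosets of $t^jWt^{-j}$ in $U$. It follows that $gB\mapsto1_{gW}$ induces a $G_1$-map $D_1\to D$.

This map is surjective because the subgroups $t^jWt^{-j}$ form a neighbourhood basis of the identity. It is injective because every element of $D_1$ is represented by a sum of cosets with a common $t$-exponent, and these give disjoint subsets of $U$. Thus $D_1\cong D$ as $G_1$-modules.

The quotient $G/G_1$ is free abelian. By the extension theorem for duality groups \cite[Theorem 9.10]{Bie81}, $G$ is a duality group over $\bF$ of some dimension $n$, and $H^n(G,\bF G)\cong D_1$ as $G_1$-modules.

We now have two actions $\sigma$ and $\sigma'$ of $G$ on $D$ that agree on the normal subgroup $G_1$. For each $g\in G$, the map $\sigma(g)^{-1}\sigma'(g)$ is an automorphism of the $G_1$-module $D_1$. By duality,
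\[\Hom_{G_1}(D_1,D_1)\cong H_{d+1}(G_1,D_1)\cong H^0(G_1,\bF)=\bF.\]
The only such automorphism is therefore the identity, and $\sigma=\sigma'$.
\end{proof}

\end{document}
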